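\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Nosc}{N^{osc}}

\begin{document}
\title{Finite Trace Formulae and the Size of the Oscillatory Part for Discrete Laplacians on Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The trace formulae of Oren, Godel and Smilansky for $d$-regular graphs are re-summed into finite formulae with one bounded phase per edge. These hold for every regular graph, Ramanujan or not, without coarse-graining. We use them to find the size of the oscillatory part for a random graph with $V$ vertices and fixed $d\ge3$. On any interval in the bulk, the largest deviation of the eigenvalue counting function from its Kesten-McKay value is $(\sqrt2/\pi+o(1))\log V$ with high probability. The best earlier bound was $V^{o(1)}$. We also prove that the counting function has Gaussian fluctuations, and that the Dyson-Mehta law for the number variance holds for all bulk intervals of length at least $(\log V)^6/V$. For magnetic graphs the same results hold with the constants of the unitary ensemble.
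\end{abstract}

\section{Introduction and preliminaries}

Regular graphs serve as expanders in computer science, as discrete relatives of hyperbolic surfaces in mathematics, and as models of Quantum Chaos in physics. In each setting a trace formula ties the spectrum to the periodic walks. It splits the spectral density into an explicit smooth part and an oscillatory part, which carries all the information about the individual graph.

Oren, Godel and Smilansky \cite{OGS} derived a family of such formulae, depending on a parameter $w$. At $w=1$ only orbits without back-scatter contribute, and the smooth part is the Kesten-McKay density. Their result has two limitations. First, the series at $w=1$ makes sense only for Ramanujan graphs. For other graphs it must be truncated, and then it cannot resolve single eigenvalues. Second, the formula does not tell how large the oscillatory part is.

The present paper deals with both points. We order the edges and group the periodic orbits according to the last edge which they use. Each group can be summed in closed form, and contributes a phase smaller than $2\pi$ in modulus. This gives an exact formula for every regular graph. When a random graph is assembled edge by edge, the phases at $w=1$ are nearly the increments of a martingale. From this we shall deduce that the oscillatory part of the counting function is asymptotically Gaussian with variance $\pi^{-2}\log V$, and that its maximum over a bulk interval is $(\sqrt2/\pi+o(1))\log V$. Both are the values of Random Matrix Theory.

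We begin by fixing the notation and recalling what is known.

\subsection{Definitions}

Fix $d\ge3$ and put $q=d-1$. A $d$-regular graph with $V$ vertices has $E=dV/2$ edges and $n=dV$ \emph{half-edges}. Let $P$ be the $n\times V$ matrix with $P_{a,i}=1$ if the half-edge $a$ is attached to the vertex $i$, and $P_{a,i}=0$ otherwise. Thus $P^TP=dI$. An edge is a pair $e=\{a,b\}$ of half-edges, and to it we assign the block
\[
\sigma=\begin{pmatrix}0&\omega\\ \bar\omega&0\end{pmatrix},\qquad |\omega|=1 .
\]
Let $J$ be the direct sum of these blocks. The \emph{adjacency matrix} is $A=P^TJP$, and the discrete Laplacian is $dI-A$. For an ordinary graph all $\omega$ equal $1$. Otherwise the graph is \emph{magnetic}. Put $B=JPP^T$ and $Y(w)=B-wJ$. Then $\tr Y(w)^t$ is the sum over $t$-periodic walks, each weighted by its magnetic phase and by a factor $1-w$ for every back-scatter. Walks with no back-scatter are called \emph{nb-walks}.

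We consider two ensembles, labelled by $\beta$. For $\beta=1$ the graph is uniform among the simple $d$-regular graphs on $V$ labelled vertices. For $\beta=2$ its edges carry, in addition, independent uniform phases $\omega$. Ensemble averages are written $\langle\cdots\rangle$, and $V\to\infty$ with $dV$ even.

Let $N(\mu)$ be the number of eigenvalues of $A$ which are at most $\mu$. The Kesten-McKay density \cite{Kesten,McKay} is
\[
\rho_{KM}(\mu)=\frac{d}{2\pi}\frac{\sqrt{4q-\mu^2}}{d^2-\mu^2},\qquad|\mu|\le2\sqrt q ,
\]
and $N_{KM}$ is its distribution function. The \emph{oscillatory part} of the counting function is
\begin{equation}
\Nosc(\mu)=N(\mu)-VN_{KM}(\mu).
\end{equation}
Throughout, $\mathcal I\subset(-2\sqrt q,2\sqrt q)$ is a fixed compact interval of positive length, and $\ell=\log n$. The positive constants $c,C$ depend only on $d$ and $\mathcal I$, unless a subscript shows a further dependence. For a matrix $K$ we write $\|K\|$ for the operator norm, and $\im K=(K-K^*)/2i$. The symbols $\Log$ and $\Arg$ denote principal values.

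\subsection{Background}

The formulae of \cite{OGS} rest on Bartholdi's identity \cite{Bartholdi}, and the case $w=1$ is also due to Mn\"ev \cite{Mnev}. They require the non-trivial spectrum to lie in $|\mu|\le2\sqrt{w(d-w)}$. The truncated version proposed in \cite{OGS} for typical non-Ramanujan graphs has a resolution of roughly $V^{-1/3}$.

Later progress on $\Nosc$ came from Green's function methods. The local Kesten-McKay law was proved by Bauerschmidt, Huang and Yau \cite{BHY} for large fixed $d$, and by Huang and Yau \cite{HY} for all $d\ge3$. The strongest bound known to us is that of Huang, McKenzie and Yau \cite{HMY}. Their rigidity theorem gives $\sup_\mu|\Nosc(\mu)|\le V^\epsilon$ with high probability, for every $\epsilon>0$. Theorem \ref{th:max} replaces this, in the bulk, by an asymptotic equality.

The fluctuations are understood at the two ends of the range of scales. In windows which hold a bounded number of eigenvalues, GOE statistics were proved recently in \cite{OpenAI} and by He, Huang and Wang \cite{HHW}. In windows much wider than $1/\log V$, Lee \cite{Lee} proved a central limit theorem for smooth linear statistics, building on the macroscopic results of \cite{DJPP,Johnson}. These works do not give the fluctuations of $N(\mu)$ or the number variance of growing windows, which are the subject of Theorem \ref{th:clt}. For the random matrix counterparts of our theorems see \cite{DM,Gustavsson,ORourke} and \cite{CFLW,BLZ}.

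Several ideas used below come from elsewhere. Joining two half-edges is the usual composition of scattering matrices \cite{KS}. Writing a characteristic polynomial as a product of successive random factors is familiar from the circular ensembles \cite{KN,BHNY}. Following a resolvent while edges are added is the idea of the Bernoulli flow of Henheik and Knowles \cite{HK}, who treat Erd\H os-R\'enyi graphs of degree $\gg(\log V)^2$. The lower bound for the maximum uses Kistler's multiscale second moment method \cite{Kistler}, as in \cite{ABB}. We use none of the local laws quoted above.

In section \ref{sec:tf} we derive the finite trace formulae and specialize to $w=1$. Section \ref{sec:evol} follows their terms while a random graph is assembled. Section \ref{sec:appl} contains the applications. The estimates for a single step are elementary but lengthy, and are proved in the appendix.

\section{A continuous family of finite Trace Formulae}\label{sec:tf}

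In this section the graph is any $d$-regular graph, possibly magnetic, with loops and parallel edges allowed. For $\im u<0$ and $\im z\ge0$ put
\begin{equation}\label{eq:K}
K_n=sPP^T-uI,\qquad s=\frac{1-u^2}{z-du},
\end{equation}
so that $JK_n=sB-uJ$. We have $\det(I+uJ)=(1-u^2)^E$ and $(I+uJ)^{-1}J=(J-u)/(1-u^2)$. Factoring out $I+uJ$ and using $\det(I-FG)=\det(I-GF)$, we obtain Bartholdi's identity
\begin{equation}\label{eq:bart}
\det(I-JK_n)=(1-u^2)^E(z-du)^{-V}\det(z-A).
\end{equation}
Our task is to take its logarithm without expanding in powers of $JK_n$.

For real $\kappa$, let $\mathcal D_\kappa$ be the set of square matrices satisfying
\begin{equation}\label{eq:ward}
K^*K\le I+\kappa\im K ,
\end{equation}
that is, $\|K-i\kappa/2\|^2\le1+\kappa^2/4$. In each dimension this set is convex and contains $0$. Principal submatrices of its members are again members. Let $\mathcal U_\kappa$ be the subset where equality holds in (\ref{eq:ward}). There $K-i\kappa/2$ is a multiple of a unitary matrix, so $K$ is normal and $K^*\in\mathcal U_{-\kappa}$.

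Choose $\kappa=(1-|u|^2)/\im u$. The map $z\mapsto(d-uz)/(z-du)$ sends the extended real line onto the circle through $1,-1,-u$, which is $|k|^2=1+\kappa\im k$. Its pole is in the lower half-plane, so it sends the upper half-plane inside the circle. The matrix $K_n$ is normal, with eigenvalues $-u$ and $(d-uz)/(z-du)$. Hence $K_n\in\mathcal D_\kappa$, and $K_n\in\mathcal U_\kappa$ for real $z$.

Let $K\in\mathcal D_\kappa$, and let $J$ be any Hermitian involution of the same size. Suppose that $JK\psi=\lambda\psi$ with $\lambda$ real and $\psi\neq0$. Then $\psi^*K\psi=\lambda\psi^*J\psi$ is real, and (\ref{eq:ward}) gives $\lambda^2\le1$. Thus \emph{$JK$ has no real eigenvalue larger than $1$}. Consequently the sum over eigenvalues
\[
\mathcal L(J,K)=\sum_{\lambda\in{\rm spec}(JK)}\Log(1-\lambda)
\]
is a continuous logarithm of $\det(I-JK)$ on the part of $\mathcal D_\kappa$ where this determinant is not zero.

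Now split the indices into an edge $e=\{a,b\}$ and the rest $r$, so that $J=\sigma\oplus J'$. If $\sigma-K_{ee}$ is invertible, \emph{closing} $e$ produces the smaller matrix
\begin{equation}\label{eq:step}
K'=K_{rr}+K_{re}(\sigma-K_{ee})^{-1}K_{er}.
\end{equation}
Given $\psi_r$, put $\psi_e=(\sigma-K_{ee})^{-1}K_{er}\psi_r$. Then $K\psi=(\sigma\psi_e,K'\psi_r)$. It follows that $\|\psi\|^2+\kappa\im\psi^*K\psi-\|K\psi\|^2$ has the same value for $(K,\psi)$ as for $(K',\psi_r)$. Therefore closing an edge preserves both $\mathcal D_\kappa$ and $\mathcal U_\kappa$.

By Schur's formula, $\det(I-JK)=\det(I-\sigma K_{ee})\det(I-J'K')$. If this product is not zero, then
\begin{equation}\label{eq:add}
\mathcal L(J,K)=\mathcal L(\sigma,K_{ee})+\mathcal L(J',K').
\end{equation}
To see this, replace $K$ by $xK$ with $0\le x\le1$. None of the determinants vanishes for $x<1$. The two sides are then continuous in $x$, agree modulo $2\pi i$, and vanish at $x=0$.

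Order the edges in any way and close them one after another. This yields matrices $K_m$ of sizes $m=n,n-2,\dots$, where $m$ is the number of half-edges still open. If $e$ is the edge closed at stage $m$, we define its phase by
\begin{equation}\label{eq:phase}
\vartheta_m=-\im\mathcal L\big(\sigma,(K_m)_{ee}\big),\qquad|\vartheta_m|<2\pi .
\end{equation}
By (\ref{eq:add}), $\sum_m\vartheta_m=-\im\mathcal L(J,K_n)$. On the other hand, (\ref{eq:bart}) gives
\[
\mathcal L(J,K_n)=E\Log(1-u^2)-V\Log(z-du)+\sum_{\mu_j\in{\rm spec}(A)}\log(z-\mu_j),
\]
where the last logarithms have imaginary parts in $[0,\pi]$. Indeed, both sides are continuous on the closed upper half-plane with the spectrum removed, they agree modulo $2\pi i$, and they have the same limit as $z\to i\infty$. Taking imaginary parts at a real point $z=\mu$, we arrive at the main result of this section.

\begin{theorem}\label{th:tf}
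Let $\mu$ be real and $\im u<0$. For every $d$-regular graph and every order of its edges,
\begin{equation}\label{eq:tf}
N(\mu)=V\Big[1-\frac1\pi\Arg(\mu-du)+\frac d{2\pi}\Arg(1-u^2)\Big]+\frac1\pi\sum_{m=2,4,\dots,n}\vartheta_m ,
\end{equation}
provided that all the matrices $\sigma-(K_m)_{ee}$ are invertible.
\end{theorem}

The proviso says that $\det(I-J_{SS}(K_n)_{SS})\ne0$ whenever $S$ is the set of half-edges closed up to some stage. For fixed $u$ this determinant is a rational function of $\mu$ with a non-zero limit at infinity, so only finitely many $\mu$ are excluded.

For $|u|=1$, the matrix $JK_n$ is the unitary evolution operator of \cite{OGS}. To recover the $w$-family, take $0<w<d$, $0<\theta<\pi$ and
\[
s=\frac{e^{-i\theta}}{\sqrt{w(d-w)}},\qquad u=ws,\qquad\mu=2\sqrt{w(d-w)}\cos\theta .
\]
Then $JK_n=sY(w)$. The determinants above are now polynomials in $s$ with constant term $1$, and again finitely many $\mu$ are excluded. The formal expansion of $-\mathcal L(J,K_n)$ is the periodic orbit series $\sum_ts^t\tr Y(w)^t/t$, which underlies the formulae of \cite{OGS}. The phase $\vartheta_m$ re-sums the orbits which traverse the edge closed at stage $m$ and no later edge.

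\subsection{The formula for periodic nb-walks ($w=1$)}

From now on $w=1$, so that
\begin{equation}\label{eq:w1}
\mu=2\sqrt q\cos\theta,\qquad u=\frac{e^{-i\theta}}{\sqrt q},\qquad K_n=u(PP^T-I),\qquad\kappa=-\frac{q-1}{\sqrt q\sin\theta}.
\end{equation}
Since $\mu-du=(1-u^2)/u$, the bracket in (\ref{eq:tf}) equals $1-\frac\theta\pi+\frac{d-2}{2\pi}\Arg(1-u^2)$. This vanishes at $\theta=\pi$, and its derivative in $\mu$ is $\rho_{KM}$. Hence
\begin{equation}\label{eq:osc}
\pi\Nosc(\mu)=\sum_m\vartheta_m(\mu).
\end{equation}
For $\mu\in\mathcal I$ the parameter $\kappa$ is bounded. Thus $\|K_m\|\le C$ for every graph and at every stage, although $\mu$ lies on the real axis. This bound takes the place of a local law in what follows.

\subsection{The magnetic and the non-magnetic case}\label{sec:trivial}

For $\beta=2$ we use (\ref{eq:w1}) as it stands. For $\beta=1$ the constant vector $\one$ needs care, and we start instead from
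\[
\hat K_n=K_n+\frac{1-qu}{n}\one\one^T .
\]
This moves the eigenvalue of $\one$ from $qu$ to $1$, so $\hat K_n\in\mathcal U_\kappa$. The properties $K=K^T$ and $K\one=\one$ are preserved by (\ref{eq:step}). For the second, take $\psi=\one$ in the computation following (\ref{eq:step}).

The change has a bounded effect. Let $S$ contain all half-edges but the last two. By (\ref{eq:add}), $\sum_{m\ge4}\vartheta_m=-\im\mathcal L(J_{SS},K_{SS})$, where $K$ is the initial matrix. Fix $x<1$ and move $K$ along the segment from $K_n$ to $\hat K_n$. The perturbation has rank one, so $\det(I-xJ_{SS}K_{SS})$ runs along a straight segment. This segment avoids $0$, so the argument changes by less than $\pi$. Now let $x\to1$.

For $\beta=1$, the symbols $K_m$ and $\vartheta_m$ will henceforth refer to the recursion started at $\hat K_n$. In both ensembles,
\begin{equation}\label{eq:main}
\Big|\pi\Nosc(\mu)-\sum_{m\ge4}\vartheta_m(\mu)\Big|\le3\pi .
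\end{equation}
Below, $m$ is always even and $4\le m\le n$.

The modified determinants are polynomials in $u$ with constant term $1-|S|/n>0$. Therefore, for all but countably many $\mu$, almost surely no determinant that we need vanishes, whatever the order of the edges. We work with such $\mu$ only. This is enough, because $N$ is right-continuous, our estimates are uniform, and $\mathcal I$ may be enlarged slightly.

\section{Evolution under random pairing}\label{sec:evol}

We build the graph by the pairing model \cite{Bollobas}. At stage $m$ we choose a uniform ordered pair $(a,b)$ of distinct open half-edges, and for $\beta=2$ a uniform $\omega$. The symbols $\Prob$ and $\E$ refer to this process, $\E_m$ is the expectation given the history up to stage $m$, and $\Delta$ is the change from $m$ to $m-2$. The event $\mathcal S$ that the final graph is simple has probability tending to $e^{-(d^2-1)/4}>0$. Conditioning on $\mathcal S$ gives our ensembles \cite{Bollobas}.

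We need two standard inequalities. The first is Freedman's \cite{Freedman}. If a complex martingale $M$ starts at $0$, has increments bounded by $\alpha$, and has conditional variances with sum at most $v$, then
\begin{equation}\label{eq:freedman}
\Prob\big(\max|M|>C(\sqrt{vt}+\alpha t)\big)\le4e^{-t}.
\end{equation}
The second concerns variables $0\le x_m\le\alpha$, with $x_m$ revealed in the step from $m$, such that $\sum\E_mx_m\le v<y$. It reads
\begin{equation}\label{eq:poisson}
\Prob\Big(\sum x_m\ge y\Big)\le(ev/y)^{y/\alpha},
\end{equation}
and follows from $\E_me^{\lambda x_m/\alpha}\le\exp\big((e^\lambda-1)\E_mx_m/\alpha\big)$ with $e^\lambda=y/v$.

\subsection{A single step}

Write $K=K_m(\mu)$ and $k_c=K_{cc}$. Let $\tilde K$ be $K_m(\tilde\mu)$ or $K_m(\tilde\mu)^*$, where $\tilde\mu\in\mathcal I$. Both choices obey (\ref{eq:step}). We follow the quantities
\[
X=\tr K,\qquad W=\sum_c|k_c|^2,\qquad Q=\sum_{i,j}|K_{ij}|^4,\qquad R=m-Q,\qquad T=\tr(I-K\tilde K).
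\]
A tilde marks the same quantities for $\tilde K$. When only one energy is involved we take $\tilde K=K$, and write $T_0$ for $T$. Put
\[
\Lambda=1+|X|+W+|\tilde X|+\tilde W,\qquad\nu=|K_{ab}|+|K_{ba}|,\qquad\eta=\nu+|k_ak_b| .
\]

\begin{lemma}\label{lem:step}
The increments of $X,W,R,T$ are bounded by $C$, and
\begin{align}
\E_m\Delta X&=-\frac{2XT_0}{m^2}+O\Big(\frac{W+1}m\Big),&\E_m|\Delta X|^2&\le C\frac{W+1}m,\label{eq:dX}\\
\E_m\Delta T&=-\frac{2T^2}{m^2}+O\Big(\frac\Lambda m\Big),&\E_m|\Delta T|^2&\le C\Big(\frac{|T|^2}{m^2}+\frac\Lambda m\Big),\label{eq:dT}\\
\E_m\Delta R&\ge-\frac{2R^2}{m^2}-C\sqrt{\frac\Lambda m}.\label{eq:dR}
\end{align}
If $R\ge m/3$ and $\lambda\ge1$, then
\begin{equation}\label{eq:dW}
\E_me^{\lambda\Delta W}\le1-c\frac Wm+C_\lambda\Big(\frac1m+\frac{\Lambda^2}{m^2}\Big).
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:phase}
Let $\tilde K=K_m(\tilde\mu)$. We have $|\vartheta_m|\le C\eta$ and
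\begin{equation}\label{eq:crude}
|\E_m\vartheta_m|+\E_m\vartheta_m^2\le C\Big(\frac1m+\frac{\Lambda^2}{m^2}\Big).
\end{equation}
With $\mathcal E=\sqrt{(Q+\tilde Q)/m}+|\tr K^2|/m+\Lambda^2/\sqrt m$, we also have
\begin{equation}\label{eq:fine}
|\E_m\vartheta_m|+\E_m|\vartheta_m|^3+\Big|\E_m\vartheta_m\tilde\vartheta_m-\frac2{\beta m^2}\re\tr(K\tilde K^*-K\tilde K)\Big|\le\frac{C\mathcal E}m .
\end{equation}
\end{lemma}

Both lemmas are proved in the appendix. By (\ref{eq:dT}), the quantity $1/T-1/m$ is nearly conserved. Initially $T=n(1-e^{-i\varphi})+O(1)$, where $\varphi=\theta+\tilde\theta$ for $\tilde K=K_m(\tilde\mu)$ and $\varphi=\theta-\tilde\theta$ for $\tilde K=K_m(\tilde\mu)^*$. For $\varphi\neq0$ we therefore set
\[
Z=\frac1T-\frac1m-\Theta,\qquad\Theta=\frac1{n(e^{i\varphi}-1)},\qquad\text{so that}\quad\re(1+m\Theta)=1-\frac m{2n}\ge\frac12 .
\]
When $|\Theta|$ is small, the initial value of $Z$ is $O(|\Theta|^2)$. While $|T|$ exceeds a large constant, $\Delta(1/T)=-\Delta T/T^2+O(|\Delta T|^2/|T|^3)$. Since $|T|\le Cm$, (\ref{eq:dT}) then gives
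\begin{equation}\label{eq:dZ}
|\Delta Z|\le\frac C{|T|^2},\qquad|\E_m\Delta Z|\le\frac{C\Lambda}{m|T|^2},\qquad\E_m|\Delta Z|^2\le\frac C{m^2|T|^2}+\frac{C\Lambda}{m|T|^4}.
\end{equation}
Similarly, $Q=n/q+O(1)$ initially, so that $Z_R=\frac1R-\frac1m-\frac1{(q-1)n}$ starts at $O(n^{-2})$.

\subsection{Stability}

For $t\ge1$ write $t_m=t+\log m$.

\begin{lemma}\label{lem:stab}
For each $\epsilon\in(0,1)$ there is a constant $C_\epsilon$ with the following property. Let $\mu\in\mathcal I$ and $t\ge C_\epsilon$. With probability at least $1-e^{-t}$, for all $m\ge C_\epsilon t$,
\[
|X|\le\epsilon t_m,\qquad W\le\epsilon t_m,\qquad\frac Qm\le C\Big(\frac mn+\sqrt{\frac{t_m}m}\Big).
\]
\end{lemma}

\begin{proof}
Put $U_1=\lambda_1\sqrt{1+|X|^2}$ and $U_2=\lambda_2W$, where $\lambda_1=4/\epsilon$ and $\lambda_2\ge\lambda_1$ will be fixed below. Take $\tilde K=K$, so that $n|\Theta|\le C$. Stop the process at the first stage $m\ge C_\epsilon t$ at which one of the inequalities
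\begin{equation}\label{eq:boot}
U_1\le4t_m,\qquad U_2\le4t_m,\qquad|Z|\le C_1\sqrt{t_m/m^3},\qquad Z_R\le C_1\sqrt{t_m/m^3}
\end{equation}
fails. They imply the assertion, because $Q/m\le m/R-1$. By taking $C_\epsilon$ large we make $t_m/m$ as small as we wish. Before the stopping time we then have $R\ge m/3$, $\re(m/T_0)\ge1/4$ and $|m/T_0|\le C$. Hence $\re T_0\ge cm$, with $c$ independent of $C_1$. Also $\Lambda\le Ct_m$.

By (\ref{eq:dZ}), up to stage $m$ the stopped $Z$ has total drift $O(t_m/m^2)$, increments $O(m^{-2})$ and total variance $O(m^{-3})$. Apply (\ref{eq:freedman}) with $2t_m$ in place of $t$. For a suitable $C_1$, the third inequality fails at $m$ with probability at most $4e^{-2t_m}$. The same holds for the fourth, since (\ref{eq:dR}) gives $|\Delta Z_R|\le Cm^{-2}$ and $\E_m\Delta Z_R\le C\sqrt{t_m}\,m^{-5/2}$.

For the first two inequalities we use
\[
\Delta\sqrt{1+|X|^2}\le\frac{\re(\bar X\Delta X)}{\sqrt{1+|X|^2}}+\frac12|\Delta X|^2 .
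\]
Together with (\ref{eq:dX}), (\ref{eq:dW}) and $\re T_0\ge cm$, this shows that before the stopping time
\begin{align*}
\E_me^{\Delta U_1}&\le1-\frac{ct_m}{\lambda_1m}+C_{\lambda_1}\frac{t_m/\lambda_2+1}m&&\text{if }U_1\ge2t_m,\\
\E_me^{\Delta U_2}&\le1-\frac{ct_m}{\lambda_2m}+C_{\lambda_2}\Big(\frac1m+\frac{t_m^2}{m^2}\Big)&&\text{if }U_2\ge2t_m .
\end{align*}
Choose first $\lambda_2$ and then $C_\epsilon$ so large that both right hand sides are at most $(1-2/m)^4$. Then $e^{U_i-4t_m}$ is a supermartingale during each excursion of $U_i$ above $2t_m$. Initially $X$ and $W$ are bounded, so $U_i<2t_n$. Since the increments are bounded, an excursion which begins at stage $m$ starts with $e^{U_i-4t_m}\le C_{\lambda_2}e^{-2t_m}$. This also bounds the probability that during this excursion $e^{U_i-4t_m}$ reaches $1$.

Summing over $m$, the probability that (\ref{eq:boot}) ever fails is at most $C_{\lambda_2}e^{-2t}\le e^{-t}$.
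\end{proof}

\subsection{The moments of the phases}

Put $p_m=\sqrt{m/n}+m^{-1/6}$, and note that $\sum_mp_m/m\le C$.

\begin{lemma}\label{lem:mom}
Let $C\le t\le10\ell$, and let $\mu,\tilde\mu\in\mathcal I$ satisfy $L=V|\mu-\tilde\mu|\ge\ell^6/2$. With probability at least $1-Ce^{-t}$, for all $m\ge t^6$,
\begin{align}
|\E_m\vartheta_m|+\E_m|\vartheta_m|^3+\Big|\E_m\vartheta_m^2-\frac2{\beta m}\Big|&\le\frac{Cp_m}m,\label{eq:mom1}\\
\Big|\E_m\vartheta_m\tilde\vartheta_m-\frac2{\beta m}1_{m>L}\Big|&\le\frac Cm\Big(p_m+\min\Big(\frac mL,\frac Lm\Big)\Big).\label{eq:mom2}
\end{align}
\end{lemma}

\begin{proof}
Let $\varphi$ be $2\theta$ or $\theta\pm\tilde\theta$, and put $L_m=\min(m,1/|\Theta|)$. The number $1/|\Theta|$ is of order $L$ for $\varphi=\theta-\tilde\theta$, and of order $n$ otherwise. In all cases $t_m\le CL_m^{1/6}$ for $m\geq t^6$. From $|1+m\Theta|\ge\max(\frac12,m|\Theta|-1)$ we see that $|1+m\Theta|$ is of order $m/L_m$.

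Stop when $|Z|>L_m^{-4/3}$, or when the bounds of Lemma \ref{lem:stab} with $\epsilon=1/2$ fail for $\mu$ or $\tilde\mu$. Until then $|T|$ is of order $L_m$. By (\ref{eq:dZ}), the total drift of $Z$ up to stage $m$ is at most
\[
C\sum_{j>m}\frac{t_j}{jL_j^2}\le C\Big(\frac{t_m}{m^2}+\ell^2|\Theta|^2\Big)\le CL_m^{-5/3}.
\]
Its increments are $O(L_m^{-2})$ and its total variance is $O(L_m^{-3})$. By (\ref{eq:freedman}), the stopped process satisfies $|Z|\le CL_m^{-17/12}<L_m^{-4/3}$ at stage $m$, except with probability $4e^{-2t_m}$. Hence, with probability $1-Ce^{-t}$, no stopping occurs at any $m\ge t^6$. On this event
\[
\frac1m\tr K\tilde K=1-\frac1{1+m\Theta+mZ}=\frac{m\Theta}{1+m\Theta}+O(m^{-1/3}).
\]
The last fraction is $1_{m>L}+O(\min(m/L,L/m))$ for $\varphi=\theta-\tilde\theta$, and $O(m/n)$ otherwise. Moreover, $\tr KK^*=m+\kappa\im X$, because $K\in\mathcal U_\kappa$. Since $\Lambda\le Cm^{1/6}$, these bounds and Lemma \ref{lem:stab} give $\mathcal E\le Cp_m$. Now apply (\ref{eq:fine}) to the pairs $(\mu,\mu)$ and $(\mu,\tilde\mu)$.
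\end{proof}

\subsection{The last edges}

If the probability of failure is to be a power of $1/n$, Lemma \ref{lem:stab} ends when $m$ is a large multiple of $\ell$. The remaining phases could still change the constant in the maximum. To exclude this we follow a smoothed $\ell^1$ norm of the diagonal of $K$. For $0<\gamma\le1$ let
\[
\phi(k)=\min_{f\in\mathbb C}\Big(\frac{|f|^2}{2\gamma}+|k-f|\Big),\qquad\Phi=\sum_c\phi(k_c).
\]
Then $\Phi\le W/2\gamma$ and $\sum_c|k_c|\le\Phi+\gamma m/2$. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:huber}
For every choice of $a,b,\omega$ we have $\Delta\Phi\le\chi+\upsilon+C\xi/\gamma$, where $|\chi|\le2\gamma$, $0\le\upsilon\le C\eta$ and $\nu\le\xi\le C$. These variables satisfy
\begin{gather*}
|\E_m\chi|\le C\frac{|X|+\Phi}m\sqrt{\frac\Phi{\gamma m}}+\frac{C\Phi}{m^2},\qquad\E_m\chi^2\le\frac{C\Phi^2}{m^2},\qquad\E_m\xi\le\frac C{\sqrt m},\\
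\E_m\upsilon\le C\min\Big(\frac{\Phi^2}{m^2}+\frac{\gamma\Phi}m,\ \frac{W^{3/2}}{\gamma m^{3/2}}\Big)+\frac C{\gamma\sqrt m}.
\end{gather*}
\end{lemma}

\begin{lemma}\label{lem:last}
Let $\delta\in(0,1)$. For every sufficiently large constant $D$, for all large $n$, and uniformly in $\mu\in\mathcal I$,
\[
\Prob\Big(\Big|\pi\Nosc(\mu)-\sum_{m>D\ell}\vartheta_m\Big|>C\delta\ell\Big)\le Cn^{-3}.
\]
\end{lemma}

\begin{proof}
We choose $\epsilon$ small in terms of $\delta$, then $D$ large, then $n$ large. Let $m_1$ and $m_2$ be the largest even integers not exceeding $D\ell$ and $\ell^{3/2}$ respectively, and put $\gamma=\epsilon\ell/m_1$. We discard a bounded number of events of probability $O(n^{-3})$.

\emph{From $m_2$ to $m_1$.} Apply Lemma \ref{lem:stab} twice, with $t=3\ell$. It gives $|X|,W\le\epsilon^2\ell$ for all $m\ge m_1$, and $W\le\gamma\epsilon^2\ell/2$ at $m_2$. Thus $\Phi\le\epsilon^2\ell/4$ at $m_2$. Stop if one of $|X|,W,\Phi$ exceeds $\epsilon^2\ell$. Summing Lemma \ref{lem:huber} over $m_1<m\le m_2$, up to the stopping time, we find
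\begin{gather*}
\sum|\E_m\chi|\le C\epsilon^{5/2}\ell+C,\qquad\sum\E_m\chi^2\le\frac{C\ell}D,\\
\sum\E_m\xi\le C\ell^{3/4},\qquad\sum\E_m\upsilon\le\frac{C\ell\log D}{\epsilon D}+o(\ell).
\end{gather*}
In the last sum we used the first entry of the minimum for $m\le D^4\ell$, and the second for larger $m$. By (\ref{eq:freedman}), the partial sums of $\chi$ are at most $C(\epsilon^{5/2}+D^{-1/2})\ell\le\epsilon^2\ell/4$. By (\ref{eq:poisson}), the sums of $\upsilon$ and of $C\xi/\gamma$ are also at most $\epsilon^2\ell/4$. So no stopping occurs, and $\Phi\le\epsilon^2\ell$ at $m_1$.

\emph{Below $m_1$.} The quantity in the lemma depends only on the history up to stage $m_1$ and on the final graph. Their joint law does not depend on how $a$ is selected afterwards, as long as $b$ is uniform among the other open half-edges. For $m\le m_1$ we select $a$ uniformly among the $m/2$ half-edges with the smallest $|k_a|$. This at most doubles $\E_m\xi$, so (\ref{eq:poisson}) gives $C\sum\xi/\gamma\le\epsilon\ell$. Since (\ref{eq:main}) holds for every order of the edges, it suffices to bound $\sum_{m\le m_1}|\vartheta_m|$ under the new rule.

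Put $\Psi=\Phi+\epsilon\ell$. Then $\sum_c|k_c|\le\Psi$, and hence $|k_a|\le2\Psi/m$. Lemma \ref{lem:huber} yields
\[
\Delta\Psi\le2\gamma+C\xi/\gamma+C\Psi|k_b|/m .
\]
Continue while $m>\delta\ell$ and $\Psi\le\ell$, and let $\Sigma$ be the sum of $|k_b|/m$ over these steps. By the discrete Gronwall inequality, $\Psi\le4\epsilon\ell e^{C\Sigma}$ throughout. The variables $\delta\ell|k_b|/m$ are bounded by $C$. Their conditional means are at most $2\delta\ell^2/m^2$, with sum at most $C\ell$. By (\ref{eq:poisson}), $\Sigma\le C/\delta$. For $\epsilon$ small enough it follows that $\Psi\le\delta^2\ell$, so the steps continue until $m\le\delta\ell$. Finally, $|\vartheta_m|\le C\eta$ and (\ref{eq:phase}) give
\[
\sum_{m\le m_1}|\vartheta_m|\le C\sum\xi+C\delta^2\ell\,\Sigma+\pi\delta\ell\le C\delta\ell.\qedhere
\]
\end{proof}

\section{Applications of the finite Trace Formula}\label{sec:appl}

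\subsection{Gaussian fluctuations and the number variance}

By (\ref{eq:mom1}), the phase at stage $m$ has variance close to $2/\beta m$. By (\ref{eq:mom2}), the phases at two energies are nearly equal for $m\gg L$ and nearly uncorrelated for $m\ll L$. This leads to the following result.

\begin{theorem}\label{th:clt}
Fix $d\ge3$ and $\beta\in\{1,2\}$. Let $\mu,\tilde\mu\in\mathcal I$ depend on $V$ in any way. Take either
\[
\mathcal N=\Nosc(\mu),\qquad v=\frac1{\beta\pi^2}\log V,
\]
or, provided that $L=V|\mu-\tilde\mu|\ge(\log V)^6$,
\[
\mathcal N=\Nosc(\tilde\mu)-\Nosc(\mu),\qquad v=\frac2{\beta\pi^2}\log L .
\]
Then $\langle\mathcal N\rangle=O(1)$ and $\langle\mathcal N^2\rangle=v+O(\sqrt v)$. Moreover, $\mathcal N/\sqrt v$ converges in distribution to a standard Gaussian.
\end{theorem}

\begin{proof}
By (\ref{eq:main}), $\mathcal N=\sum_mx_m+O(1)$, where $\pi x_m$ is $\vartheta_m$ or $\tilde\vartheta_m-\vartheta_m$. Let $\pi^2v_m$ be $2/\beta m$ in the first case and $(4/\beta m)1_{m\le L}$ in the second. Then $\sum v_m=v+O(1)$. For each $m\ge C$ apply Lemma \ref{lem:mom} with $t=\min(m^{1/6},10\ell)$. Its bounds fail at stage $m$ with probability $O(m^{-10})$, and the phases are always bounded. Hence, in the norm of $L^2(\Prob)$,
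\begin{equation}\label{eq:L2}
\sum_m\big(\|\E_mx_m\|_2+\|\E_mx_m^2-v_m\|_2\big)\le C .
\end{equation}
In particular $\mathcal N$ differs from the martingale sum $M=\sum_m(x_m-\E_mx_m)$ by $O(1)$ in $L^2$. This remains true after conditioning on $\mathcal S$, so it suffices to treat $M$.

Let $M_j$ be the part of $M$ with $2^{-j-1}n<m\le2^{-j}n$, and let $w_j$ be the sum of its conditional variances. By (\ref{eq:L2}), $\|w_j\|_2\le C$ and $\|\sum_jw_j-v\|_2\le C$. Since the increments are bounded, Burkholder's inequality \cite{HH} gives $\E M_j^4\le C(\E w_j^2+1)\le C$.

Let $\mathcal S_j\supset\mathcal S$ be the event that the edges closed before the $j$-th block form a simple graph. Any given pair is a loop, or is parallel to another pair, with probability $O(1/n)$. Hence $\Prob(\mathcal S_j\setminus\mathcal S)\le C2^{-j}$. The variables $M_j$, $M_j^2-w_j$ and $M_iM_j$ with $i<j$ have integral zero over $\mathcal S_j$. By the Cauchy-Schwarz inequality, their integrals over $\mathcal S$ are $O(2^{-j/2})$. Summation gives $\langle M\rangle=O(1)$ and $\langle M^2\rangle=v+O(1)$.

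Finally, take $j=\lfloor\sqrt v\rfloor$. The blocks before the $j$-th contribute $O(v^{1/4})$ in $L^2$. Conditionally on $\mathcal S_j$, the rest of $M/\sqrt v$ is a martingale whose increments tend to zero uniformly, and whose total conditional variance tends to $1$ in probability. By the martingale central limit theorem \cite{HH} it is asymptotically standard Gaussian. Since $\Prob(\mathcal S_j\setminus\mathcal S)\to0$, the same holds conditionally on $\mathcal S$.
\end{proof}

\subsection{The maximum of the oscillatory part}

We now come to the main result of the paper.

\begin{theorem}\label{th:max}
Fix $d\ge3$, $\beta\in\{1,2\}$ and a compact interval $\mathcal I\subset(-2\sqrt{d-1},2\sqrt{d-1})$ of positive length. For either sign, as $V\to\infty$,
\[
\frac1{\log V}\,\sup_{\mu\in\mathcal I}\ \pm\big(N(\mu)-VN_{KM}(\mu)\big)\ \longrightarrow\ \frac1\pi\sqrt{\frac2\beta}\qquad\text{in probability.}
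\]
\end{theorem}

\begin{proof}
Since $\Prob(\mathcal S)\ge c$, we may work in the pairing model. We treat the sign $+$. For the other sign, replace $\vartheta_m$ by $-\vartheta_m$. Fix a small $\delta>0$ and a large integer $H$. For $1\le j\le H$ let $S_j(\mu)$ be the sum of $\vartheta_m(\mu)$ over the block $n^{1-j/H}<m\le n^{1-(j-1)/H}$, and put $S=\sum_{j=3}^{H-1}S_j$.

\emph{The outer blocks.} Consider the stages $m>D\ell$ in the blocks $1$, $2$ and $H$. By Lemma \ref{lem:stab}, $\Lambda\le C\ell$ at all of them, except with probability $n^{-3}$. While this bound holds, (\ref{eq:crude}) gives
\[
\log\E_me^{\pm4\vartheta_m/\delta}\le C_\delta(1/m+\ell^2/m^2).
\]
These terms add up to at most $C_\delta\ell(1/H+1/D)$, which is less than $\ell$ for large $H$ and $D$. By Markov's inequality, the sum of these phases exceeds $\delta\ell$ in modulus with probability $O(n^{-3})$. Together with Lemma \ref{lem:last}, this gives
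\begin{equation}\label{eq:outer}
\Prob\big(|\pi\Nosc(\mu)-S(\mu)|>C\delta\ell\big)\le Cn^{-3}.
\end{equation}

\emph{The inner blocks.} Let $\mathcal M\subset\mathcal I$ be a set of at most $n$ points, at mutual distances at least $\ell^6/V$. Consider a stage $m$ in the blocks $3,\dots,H-1$. If (\ref{eq:mom1}) or (\ref{eq:mom2}) fails there for a point or a pair in $\mathcal M$, replace all $\vartheta_m(\mu)$, $\mu\in\mathcal M$, by independent fair signs multiplied by $\sqrt{2/\beta m}$. By Lemma \ref{lem:mom} with $t=10\ell$, the probability that anything is replaced is $O(n^{-8})$.

In these blocks $p_m\le2n^{-1/6H}$. If $|\mu-\tilde\mu|\ge n^{-(j-3/2)/H}$, then also $m/L\le Cn^{-1/2H}$ throughout block $j$, and we say that this block \emph{separates} $\mu$ and $\tilde\mu$. Expanding the exponential to second order at each step, we obtain for the modified sums
\begin{equation}\label{eq:laplace}
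\E\big[e^{\lambda S_j(\mu)+\tilde\lambda S_j(\tilde\mu)}\,\big|\,\text{earlier blocks}\big]=(1+o(1))\exp\frac{(\lambda^2+\tilde\lambda^2)\ell}{2\beta H},
\end{equation}
provided that $\tilde\lambda=0$ or that block $j$ separates the two points. The error is bounded deterministically, uniformly for bounded $\lambda,\tilde\lambda$. From now on $\lambda=\sqrt{2\beta}$.

\emph{Upper bound.} Apply (\ref{eq:laplace}) with $\mathcal M=\{\mu\}$. Markov's inequality gives $\Prob(S(\mu)>\sqrt{2/\beta}\,\ell)\le Cn^{-1-3/H}$. Take a union bound, using (\ref{eq:outer}), over a grid of $O(n)$ points with mesh at most $1/n$ which covers $\mathcal I$. Since $N$ is monotone and $VN_{KM}$ changes by $O(1)$ between grid points, we get $\sup_{\mathcal I}\pi\Nosc\le(\sqrt{2/\beta}+C\delta)\ell$ with probability tending to $1$.

\emph{Lower bound.} Let $\mathcal M$ be a grid across $\mathcal I$ with spacings between $n^{-1+1/H}$ and $2n^{-1+1/H}$. Put $x=\sqrt{2/\beta}\,\ell/H$ and
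\[
\Omega(\mu)=\prod_{j=3}^{H-1}e^{\lambda S_j(\mu)-\ell/H}\,1_{\{|S_j(\mu)-x|\le\ell^{2/3}\}} .
\]
Without the indicators, this product has mean $1+o(1)$, by (\ref{eq:laplace}). Its mean stays bounded after multiplication by $e^{\pm(S_j-x)/\sqrt\ell}$, again by (\ref{eq:laplace}). So each indicator removes only $O(e^{-\ell^{1/6}})$, and $\E\Omega(\mu)=1+o(1)$.

If all the inner blocks separate $\mu$ and $\tilde\mu$, then $\E\Omega(\mu)\Omega(\tilde\mu)\le1+o(1)$. Otherwise the blocks which do not separate them are $j=3,\dots,i+2$, for some $1\le i\le H-3$. Then $|\mu-\tilde\mu|<n^{-(i+1/2)/H}$. Such pairs, including those with $\mu=\tilde\mu$, form a fraction $O(n^{-(i+1/2)/H})$ of $\mathcal M^2$. In each of these $i$ blocks the factor of $\Omega(\tilde\mu)$ is at most $n^{1/H+o(1)}$, because $\lambda x=2\ell/H$. Applying (\ref{eq:laplace}) to the other factors gives $\E\Omega(\mu)\Omega(\tilde\mu)\le n^{i/H+o(1)}$.

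It follows that the average of $\Omega$ over $\mathcal M$ has mean $1+o(1)$ and second moment at most $1+o(1)$. It is therefore positive with probability tending to $1$. In that case $S(\mu)\ge(H-3)(x-\ell^{2/3})$ for some $\mu\in\mathcal M$. By (\ref{eq:outer}) and a union bound over $\mathcal M$,
\[
\sup_{\mathcal I}\pi\Nosc\ge\big(\sqrt{2/\beta}\,(1-3/H)-C\delta\big)\ell
\]
with probability tending to $1$. Since $\delta$ can be arbitrarily small and $H$ arbitrarily large, the theorem follows.
\end{proof}

\section{Discussion}

The Ramanujan condition in \cite{OGS} is needed to expand a logarithm in a power series. The logarithm itself is always available, because $JK$ has no real eigenvalue beyond $1$. Grouping the orbits by their last edge evaluates it in finitely many steps.

All values of $w$ give an exact formula, but $w=1$ is again special. It is the only value for which the diagonal of $s(PP^T-wI)$ vanishes. Lemma \ref{lem:stab} shows that random pairing keeps the diagonal small, and this is why the phases are nearly centered.

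Theorem \ref{th:max} can be read as a statement about single eigenvalues. Order them increasingly, and define $\gamma_j$ by $VN_{KM}(\gamma_j)=j$. Since $\mu_j\le\mu$ is equivalent to $N(\mu)\ge j$, the theorem applied to intervals slightly larger and slightly smaller than $\mathcal I$ gives
\[
\max_{\gamma_j\in\mathcal I}\ \frac{V\rho_{KM}(\gamma_j)\,|\mu_j-\gamma_j|}{\log V}\longrightarrow\frac1\pi\sqrt{\frac2\beta}\qquad\text{in probability.}
\]

Some questions remain open here. The parameter $\kappa$ diverges at $\pm2\sqrt{d-1}$, so we do not improve on \cite{HMY} at the spectral edges. We have not treated the number variance for $L<(\log V)^6$, nor the lower order terms of the maximum. Our formulae for the fluctuations carry an error of order one, so they do not extend the central limit theorem of \cite{Lee} for smooth statistics, whose variance is bounded.

\appendix
\section{The one-step estimates}

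We use two averaging rules. If the matrix $F$ and the vectors $f,g$ are known at stage $m$, and $\|F\|\le C$, then for every integer $j$
\begin{equation}\label{eq:avg}
|\E_m\omega^jF_{ab}|+\E_m|F_{ab}|^2\le\frac Cm,\qquad
\E_mf_ag_b=\frac{\sum f_c\sum g_c-\sum f_cg_c}{m(m-1)} .
\end{equation}
In particular $\E_m\|K_{ee}\|^2\le C(W+1)/m$ and $\E_m\eta^2\le C(1/m+W^2/m^2)$. Since $K\in\mathcal U_\kappa$,
\begin{equation}\label{eq:rows}
\sum_c|K_{ca}|^2=\sum_c|K_{ac}|^2=1+\kappa\im k_a .
\end{equation}
We also use Schur's test: a matrix with bounded absolute row and column sums has bounded norm.

The matrix $K'-K_{rr}$ has rank at most two. Its norm is bounded, because $K$ and $K'$ both lie in $\mathcal U_\kappa$. So its trace norm is bounded, and this bounds $\Delta X$, $\Delta W$ and $\Delta T$. In trace norm,
\begin{equation}\label{eq:exp}
K'=K_{rr}+K_{re}MK_{er}+O(\|K_{ee}\|^2),\qquad
M=\sigma+\sigma K_{ee}\sigma=\begin{pmatrix}k_b&\omega+\omega^2K_{ba}\\ \bar\omega+\bar\omega^2K_{ab}&k_a\end{pmatrix}.
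\end{equation}
For $\|K_{ee}\|\le1/2$ this is the Neumann series. Otherwise it follows from the bound on the trace norm.

\subsection{The traces}

Call an entry \emph{small} if it belongs to $K_{ee}$ or $\tilde K_{ee}$, or if it is the $(a,b)$ or $(b,a)$ entry of a product of $K$'s and $\tilde K$'s. We shall meet bounded terms of three types:
\begin{itemize}
\item[(i)] $\omega^jF_{ab}$ or $\omega^jF_{ba}$, with $F$ as in (\ref{eq:avg});
\item[(ii)] $k_af_b$ or $k_bf_a$ with a bounded vector $f$, and the same with $\tilde k$;
\item[(iii)] terms bounded by a product of two small entries.
\end{itemize}
By (\ref{eq:avg}), each has mean and second moment $O(\Lambda/m)$. For (i) and (iii), and for the second moment of (ii), one may replace $\Lambda$ by $1+W+\tilde W$.

Since $K_{er}K_{re}=(K^2)_{ee}-K_{ee}^2$, (\ref{eq:exp}) gives
\[
\Delta X=-k_a\big(1-(K^2)_{bb}\big)-k_b\big(1-(K^2)_{aa}\big)+\text{terms of types (i) and (iii)}.
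\]
With (\ref{eq:avg}) this proves (\ref{eq:dX}).

Put $\Gamma=K\tilde K$ and $\tilde\Gamma=\tilde KK$. Up to terms of type (iii), (\ref{eq:exp}) gives
\begin{align*}
\Delta\tr\Gamma={}&-\tr\Gamma_{ee}-\tr\tilde\Gamma_{ee}+\tr(M\Gamma_{ee}\tilde M\tilde\Gamma_{ee})\\
&+\tr\big(M(K\tilde KK)_{ee}\big)-\tr\big(\sigma K_{ee}\tilde\Gamma_{ee}+\sigma\Gamma_{ee}K_{ee}\big)\\
&+\tr\big(\tilde M(\tilde KK\tilde K)_{ee}\big)-\tr\big(\sigma\tilde K_{ee}\Gamma_{ee}+\sigma\tilde\Gamma_{ee}\tilde K_{ee}\big).
\end{align*}
Expand the traces. A term whose only small factor is off-diagonal is of type (i), since diagonal factors can be absorbed in $F$. A term whose only small factor is diagonal arises only from the first trace in the second or third line, and is of type (ii). Collecting the terms with no small factor, we find that
\[
\Delta T=-(1-\Gamma_{aa})(1-\tilde\Gamma_{bb})-(1-\Gamma_{bb})(1-\tilde\Gamma_{aa})+\text{terms of types (i)--(iii)}.
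\]
This gives the mean in (\ref{eq:dT}). By (\ref{eq:rows}), $|\Gamma_{cc}|^2\le(1+\kappa\im k_c)(1+\tilde\kappa\im\tilde k_c)$. Hence
\[
\sum_c|1-\Gamma_{cc}|^2\le2\re T+C\Lambda ,
\]
and likewise for $\tilde\Gamma$. Since $\Lambda\le Cm$, the second moment in (\ref{eq:dT}) follows from (\ref{eq:avg}).

\subsection{The fourth powers}

By Schur's test, the matrix with entries $|K_{ij}|^3$ has bounded norm whenever $K$ has. So $Q$ is Lipschitz in the trace norm on sets of bounded operator norm. This bounds $\Delta R$. It also lets us replace $K'$ by $K_{rr}+\Pi$ at a cost $C\|K_{ee}\|$, where $\Pi_{ij}=\omega K_{ia}K_{bj}+\bar\omega K_{ib}K_{aj}$. Note that $\E_m\|K_{ee}\|\le C\sqrt{\Lambda/m}$.

Deleting the rows and columns $a,b$ lowers $Q$ on average by $4Q/m+O(\E_m\|K_{ee}\|)$. For $i,j\in r$,
\[
|K_{ij}+\Pi_{ij}|^4\le|K_{ij}|^4+4\re(F_{ji}\Pi_{ij})+C|K_{ij}||\Pi_{ij}|^2+|\Pi_{ij}|^4,\qquad F_{ji}=\overline{K_{ij}}\,|K_{ij}|^2 .
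\]
Here $\|F\|\le C$, and $\sum F_{ji}\Pi_{ij}=\tr\sigma(KFK)_{ee}+O(\|K_{ee}\|)$, where the trace is of type (i). Next, $\E_m|\Pi_{ij}|^2\le C/m^2$ and $\sum|K_{ij}|\le Cm^{3/2}$, so the third terms contribute $O(m^{-1/2})$.

In $|\Pi_{ij}|^4$ the two pure terms have total mean $2Q^2/m^2+O(1/m)$. The mixed terms are bounded by $C|K_{ia}K_{bj}|^2(|K_{ib}|^2+|K_{aj}|^2)$ plus the same expression with $a$ and $b$ exchanged. By (\ref{eq:rows}) their total mean is $O(1/m)$. Thus $\E_m\Delta Q\le-4Q/m+2Q^2/m^2+C\sqrt{\Lambda/m}$, which is (\ref{eq:dR}).

\subsection{The diagonal}

Put $\tau=\omega K_{ba}+\bar\omega K_{ab}$. Then
\begin{equation}\label{eq:det}
\det(I-\sigma K_{ee})=1-\tau+K_{ab}K_{ba}-k_ak_b .
\end{equation}
When $\eta$ is below a small constant $c_0$, Cramer's rule gives
\[
(\sigma-K_{ee})^{-1}=\begin{pmatrix}k_b&\omega\\ \bar\omega&k_a\end{pmatrix}+O(\eta).
\]
Define $G_{ij}=K_{ij}K_{ji}/(1+|\kappa k_j|)$ for $i\ne j$, and $G_{jj}=0$. By (\ref{eq:rows}), the matrix $|G|$ of absolute values has \emph{column sums at most $1$}, bounded row sums, and hence bounded norm. For $c\in r$ write
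\[
k'_c=k_c+G_{ca}k_b+G_{cb}k_a+\zeta_c+y_c,\qquad\zeta_c=\Pi_{cc}.
\]
If $\eta\le c_0$, then $|y_c|\le C\eta\sum_{j\in e}(|K_{cj}|^2+|K_{jc}|^2)$. In any case $\|y\|_1\le C$. Also $\|\zeta\|_1\le C$ and $\E_m\|\zeta\|_2^2\le C/m$.

Put $o_j=|k_j|+\sum_c(|K_{cj}|^2+|K_{jc}|^2)|k_c|$. This vector is bounded, and $\|o\|_2^2\le CW$ by Schur's test. Distinguishing $\eta\le c_0$ from $\eta>c_0$, we obtain in both cases
\begin{equation}\label{eq:y}
\|y\|_1\le C\eta,\qquad\sum_{c\in r}\big(|k_c'-y_c|+|y_c|\big)|y_c|\le C\eta\,(\eta+\|\zeta\|_2+o_a+o_b).
\end{equation}

Now let $f$ be any bounded vector known at stage $m$, and set $f'_c=f_c+G_{ca}f_b+G_{cb}f_a+\zeta_c$ for $c\in r$. Put $h=G^T\bar f$, $F=K\,{\rm diag}(\bar f)K$ and
\begin{align*}
\alpha&=(1-\|G_{\cdot a}\|_2^2)|f_b|^2+(1-\|G_{\cdot b}\|_2^2)|f_a|^2\ \ge0,\\
\xi&=\nu+\|\zeta\|_2+(|G|^T|G|)_{ab}+|\tr\sigma F_{ee}| .
\end{align*}
Then $\xi\le C$ and $\E_m\xi^2\le C/m$. We have $\sum_{c\in r}\bar f_cG_{ca}=h_a+O(\nu^2)$ and $\sum_{c\in r}\bar f_c\zeta_c=\tr\sigma F_{ee}+O(\nu(|f_a|+|f_b|))$. Expanding the square therefore gives
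\begin{equation}\label{eq:f}
\|f'\|_2^2\le\|f\|_2^2-\alpha+2\re\big(f_bh_a+f_ah_b+\tr\sigma F_{ee}\big)+C\xi(\xi+|f_a|+|f_b|).
\end{equation}

\emph{Proof of (\ref{eq:dW}).} Take $f=k$, so that $k'=f'+y$. By (\ref{eq:y}) and (\ref{eq:f}), $\Delta W\le-\alpha+\Xi$ with the bounded variable
\[
\Xi=2\re\big(k_bh_a+k_ah_b+\tr\sigma F_{ee}\big)+C(\xi+\eta)(\xi+\eta+o_a+o_b).
\]
Put $\varrho^2=1/m+\Lambda^2/m^2$. From (\ref{eq:avg}), $\|h\|_2^2\le CW$ and the Cauchy-Schwarz inequality,
\[
\E_m\Xi^2\le C\varrho^2,\qquad|\E_m\Xi|+\E_m\alpha|\Xi|\le C\varrho\big(\varrho+\sqrt{W/m}\big).
\]
Since $\sum|G_{ij}|^2\le Q$ and $R\geq m/3$, we also have $\E_m\alpha\ge2(R-1)W/m^2\ge W/6m$. For $\lambda\ge1$,
\[
e^{\lambda\Delta W}\le(1-c\alpha)(1+\lambda\Xi+C_\lambda\Xi^2).
\]
Take the mean, and bound $C_\lambda\varrho\sqrt{W/m}$ by a small multiple of $W/m$ plus $C_\lambda\varrho^2$. This completes the proof of Lemma \ref{lem:step}.

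\emph{Proof of Lemma \ref{lem:huber}.} Let $f_c$ be the minimizer in $\phi(k_c)$, which is the point of the disc $|f|\le\gamma$ nearest to $k_c$. Put $g=k-f$. Then $\Phi=\|f\|_2^2/2\gamma+\|g\|_1$. We have $k'-y=f'+g'$, where $g'_c=g_c+G_{ca}g_b+G_{cb}g_a$ for $c\in r$. The bound on the column sums gives $\|g'\|_1\le\|g\|_1$. By the definition of $\phi$ and by (\ref{eq:f}), $\Delta\Phi\le\chi+\upsilon+C\xi/\gamma$, where
\[
\chi=\frac1\gamma\re(f_bh_a+f_ah_b),\qquad\upsilon=\sum_{c\in r}|\phi(k'_c)-\phi(k'_c-y_c)| .
\]
The bounds on $\chi$ follow from (\ref{eq:avg}), since $|f_c|,|h_c|\le\gamma$, $\|f\|_2^2+\|h\|_2^2\le C\gamma\Phi$ and $|\sum f_c|\le|X|+\Phi$.

The gradient of $\phi$ at $k$ has length $\min(1,|k|/\gamma)$. The bound $1$ gives $\upsilon\le\|y\|_1\le C\eta$. Since $\sum|k_c|\le\Phi+\sqrt{2\gamma\Phi m}$, this yields the first estimate of $\E_m\upsilon$. The bound $|k|/\gamma$ and (\ref{eq:y}) give $\gamma\upsilon\le C\eta(\eta+\|\zeta\|_2+o_a+o_b)$. The mean of the right hand side is at most $C((W/m)^{3/2}+m^{-1/2})$, which is the second estimate.

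\subsection{The phases}

It remains to prove Lemma \ref{lem:phase}. When $\eta$ is small, so are the trace and the determinant of $\sigma K_{ee}$, and hence both its eigenvalues. Then $\mathcal L(\sigma,K_{ee})$ is the principal logarithm of (\ref{eq:det}), and
\begin{equation}\label{eq:theta}
\vartheta_m=\im\Big[\tau+\tfrac12\big(\omega^2K_{ba}^2+\bar\omega^2K_{ab}^2\big)+k_ak_b\Big]+O\big(\nu^3+\eta|k_ak_b|\big).
\end{equation}
When $\eta$ is not small, (\ref{eq:theta}) holds because $|\vartheta_m|<2\pi$. This gives $|\vartheta_m|\le C\eta$, and with (\ref{eq:avg}) it gives (\ref{eq:crude}).

By the Cauchy-Schwarz inequality, $\E_m\nu^3\le Cm^{-1}\sqrt{Q/m}$ and
\[
\E_m(\eta+\tilde\eta)\big(|k_ak_b|+|\tilde k_a\tilde k_b|\big)\le C\Lambda^2m^{-3/2}.
\]
Hence the error in (\ref{eq:theta}), as well as $|\vartheta_m|^3$ and $|\vartheta_m\tilde\vartheta_m-\im\tau\im\tilde\tau|$, has mean $O(\mathcal E/m)$. Also $|\E_mk_ak_b|\le C\Lambda^2/m^2$.

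For $\beta=2$ the first two terms in the bracket of (\ref{eq:theta}) average to zero over $\omega$. For $\beta=1$ we have $K=K^T$ and $K\one=\one$, by section \ref{sec:trivial}. Then
\[
\E_m\tau=\frac{2(m-X)}{m(m-1)},\qquad\E_mK_{ab}^2=\frac{\tr K^2-\sum k_c^2}{m(m-1)},
\]
and both imaginary parts are $O(\mathcal E/m)$. Finally, in both ensembles,
\[
\E_m\tau\tilde\tau=\frac4\beta\,\frac{\tr K\tilde K-\sum k_c\tilde k_c}{m(m-1)},
\]
and conjugating $\tilde\tau$ amounts to replacing $\tilde K$ by $\tilde K^*$. Since $2\im\tau\im\tilde\tau=\re(\tau\bar{\tilde\tau}-\tau\tilde\tau)$, (\ref{eq:fine}) follows.

\end{document}
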